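\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Dno}{\mathcal{D}_{\mathrm{no}}}
\newcommand{\Dyes}{\mathcal{D}_{\mathrm{yes}}}
\newcommand{\hubs}{\mathtt{HiddenHubs}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\inj}{inj}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\title{Lower Bounds and Algorithms for Estimating Matching Size\\ in Insertion-Only Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{titlepage}
\maketitle
\thispagestyle{empty}
\begin{abstract}
The greedy algorithm estimates the maximum matching size of a graph stream to
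within a factor of $2$ in $O(n\log n)$ bits. It is a longstanding question
whether a constant, or even polylogarithmic, factor is possible in much less
space when the edges are inserted in adversarial order. Lower bounds for large
factors were known for linear sketches and for deterministic algorithms, but not
for general randomized ones.

We show that it is not: every one-pass $n^{o(1)}$-approximation needs
$n^{1-o(1)}$ bits, even on simple graphs. We also show that polylogarithmic
space allows no factor better than $\widetilde\Omega(n^{1/4})$ on simple graphs,
and none better than $\widetilde\Omega(\sqrt n)$ when edges may repeat. The last
bound is tight up to logarithmic factors.

Our instances come from measuring the cost of the technique with which
Kallaugher and Price separated streaming from sketching, namely sampling an edge
and waiting for the related edges that arrive later. On sparse graphs this
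technique succeeds. Applying it recursively, we obtain a $(3+\eps)$-approximation
in $O(\log^2 n)$ bits for graphs of any fixed arboricity $\kappa$, and $2+\eps$ if
they are bipartite. The previous factor was $\kappa+2+\eps$.
\end{abstract}
\end{titlepage}

\section{Introduction}

Suppose the edges of an $n$-vertex graph arrive one at a time, in an order chosen
by an adversary, and we would like to know roughly how large its maximum matching
is. Keeping a maximal matching gives a $2$-approximation in $O(n\log n)$ bits. But
the answer is a single number, so one might hope to estimate it in far less space
than a matching occupies.

There are good reasons for this hope. If the edges arrive in random order,
polylogarithmic space suffices for a polylogarithmic
approximation~\cite{KKS14,KMNT20}. If the graph has bounded arboricity, it
suffices for a constant approximation in every order~\cite{CJMM17,MV18}. For
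general graphs in adversarial order, however, the best known
$\alpha$-approximation takes $\Ot(n/\alpha^2)$ space~\cite{AKL17}, and so
polylogarithmic space gives only $\alpha\approx\sqrt n$.

The lower bounds have been far from this. Beating $3/2$ takes $\Omega(\sqrt n)$
bits~\cite{EHLMO15}, and factors close to $1$ take more~\cite{BS15,AKL17}. As far
as we know, nothing has ruled out a randomized $100$-approximation in
polylogarithmic space. The usual two-player reductions cannot rule it out: if a
graph is split between two players, one of them holds half of a maximum matching,
so sending one number gives a $2$-approximation.

\paragraph{Sampling and waiting.}
For \emph{linear sketches}, polynomial lower bounds are known even for large
$\alpha$~\cite{AKL17}. They rest on the difficulty that simultaneous players have
in coordinating their samples. Kallaugher and Price~\cite{KP20} showed, for
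problems about triangles, that a streaming algorithm can escape such a bound
entirely. Whatever the order of the stream, some part of each triangle is
completed last. An algorithm can therefore sample an early part, and use it to
decide which later updates to watch. We call this \emph{sampling and waiting}.

In this paper we determine what this idea can do for matchings. Waiting occupies
memory, and we construct streams on which the samples are so rarely useful that
the wait cannot be afforded. We then prove that no other algorithm succeeds on
these streams. This answers the question above: the space used by the greedy
algorithm is optimal up to $n^{o(1)}$, even for an $n^{o(1)}$-approximation of
the size.

\paragraph{Sparse graphs.}
Our hard graphs are dense. In sparse graphs waiting is cheap, and it can be done
recursively, with each later edge starting a wait of its own. We use this to
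simulate the greedy algorithm on an auxiliary graph, which gives an approximation
factor that does not grow with the arboricity.

\subsection{Definitions}

We write $\mu(G)$ for the maximum matching size of $G$ and $\mu^*(G)$ for the
maximum weight of a fractional matching. Recall that
$\mu\le\mu^*\le\frac32\mu$, and that $\mu=\mu^*$ in bipartite graphs.

\begin{definition}
A \emph{graph stream} is a sequence of edges on $n$ vertices. It is
\emph{simple} if no edge appears twice. An algorithm uses $s$ bits if it reads the
stream once and has at most $2^s$ states between updates. It is an
\emph{$\alpha$-approximation} if, on every stream, its output lies in
$[\mu/\alpha,\mu]$ with probability at least $2/3$.
\end{definition}

We count every algorithm as using at least $\log_2 n$ bits. Our lower bounds
allow nonuniform algorithms with free access to unlimited randomness. We write
$\TV$ for total variation distance and $\KL$ for relative entropy in nats. We use
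the following standard consequence of the chain rule.

\begin{fact}\label{fact:kl}
If a product distribution is conditioned on an event of probability $p$, the
relative entropies of the new marginals with respect to the old ones sum to at
most $\ln(1/p)$.
\end{fact}

\subsection{Our Results: Lower Bounds}

\paragraph{Small approximation factors.}
Our main result is a nearly linear lower bound.

\begin{restatable}{theorem}{thmmain}\label{thm:main}
For every $\delta\in(0,1)$ there is a $C=O(\delta^{-2}\log(2/\delta))$ such that,
for all sufficiently large $n$ and all $\alpha\ge2$, every $\alpha$-approximation
for simple graph streams uses at least $n^{1-\delta}/\alpha^{C}$ bits.
\end{restatable}

In particular, $\alpha=n^{o(1)}$ requires $n^{1-o(1)}$ bits. Together
with~\cite{KKS14}, this gives an exponential gap between adversarial and random
order.

\paragraph{Large approximation factors.}
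Our second result has a better dependence on $\alpha$.

\begin{restatable}{theorem}{thmlarge}\label{thm:large}
Every $\alpha$-approximation for graph streams uses $\Omega(\sqrt n/\alpha)$ bits.
Every $\alpha$-approximation for simple graph streams uses
$\Omega(n^{1/4}/\alpha)$ bits.
\end{restatable}

The algorithm of~\cite{AKL17} runs greedy on random vertex subsets, so repeated
edges do not affect it. Hence, when repetitions are allowed, the best factor
achievable in polylogarithmic space is $\widetilde\Theta(\sqrt n)$. For simple
streams we leave a gap between $n^{1/4}$ and $n^{1/2}$. We also do not determine
the exact tradeoff at intermediate values of $\alpha$.

Both proofs show that it is hard to tell a small vertex cover from a large
matching. They therefore apply to estimating $\mu^*$ or the vertex cover number
as well. By passing to the double cover, they also apply to bipartite graphs.

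\subsection{Our Results: Algorithms}

\begin{restatable}{theorem}{thmalg}\label{thm:alg}
For every $\eps\in(0,1)$ there is an algorithm for simple streams of graphs of
arboricity at most $\kappa$ that estimates $\mu^*$ to within a factor of $2+\eps$ in
$2^{O(\kappa/\eps^2)}\log^2 n$ bits. In the same space, $\mu$ has a
$(3+\eps)$-approximation, and a $(2+\eps)$-approximation if the graph is bipartite.
\end{restatable}

The previous factor in polylogarithmic space was $\kappa+2+\eps$~\cite{MV18},
although that algorithm's space depends much more mildly on $\kappa$ and $\eps$.
For planar graphs the factor improves from $5+\eps$ to $3+\eps$.

\section{Related Work}

\paragraph{Lower bounds for matching size.}
Esfandiari et al.~\cite{EHLMO15} proved the $\Omega(\sqrt n)$ bound for factors
below $3/2$. For $(1+\eps)$-approximation, Bury and Schwiegelshohn~\cite{BS15}
proved an $n^{1-O(\eps)}$ bound, which was strengthened in~\cite{AKL17} and
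extended to multiple passes in~\cite{AKSY20,AN21}. Chakrabarti and
Kale~\cite{CK16} handled large factors for deterministic algorithms.

\paragraph{Sketching and streaming.}
Assadi, Khanna and Li~\cite{AKL17} proved an $\Omega(n/\alpha^2)$ bound for linear
sketches. Sketching bounds can be transferred to streams with deletions, now even
to streams of polynomial length~\cite{JLY26}. The separations of~\cite{KP20} show
that there is no general transfer of this kind for sufficiently restricted
streams. Our instances keep the outline of those in~\cite{Kon15,AKLY16,AKL17}, in
which many players share a small set of vertices and cannot tell the shared
vertices from their private ones. We have to show that this stays true when each
player receives a message from players who know the shared set.

\paragraph{Locally similar graphs.}
Graphs whose local structure hides their matching size appear in the work of
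Kuhn, Moscibroda and Wattenhofer~\cite{KMW16}. Kapralov et al.~\cite{KMNT20} use
pairs of graphs with equal local statistics to prove a sampling lower bound. We
need a similar pair, and build it from standard facts about homomorphism
counts~\cite{Lov12} and from the observation of~\cite{BNR96} that tensor powers
amplify large independent sets. Splitting a planted subgraph among many players is
also used in communication bounds for planted clique~\cite{RWYZ21}.

\paragraph{Algorithms that watch later edges.}
The triangle counting algorithms of~\cite{KP20} build on that of Jowhari and
Ghodsi~\cite{JG05}. For matchings, \cite{CJMM17,MV18} count the edges that have few
later neighbors, and we use their method of sampling these edges. We also use the
bounded-degree sparsifier of Solomon~\cite{Sol18}. Estimating matching size by
simulating greedy locally goes back to Nguyen and Onak~\cite{NO08}, whose
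simulation needs access to all neighbors of an edge.

\section{Overview of Techniques}

\subsection{Lower Bounds}

\paragraph{The cost of waiting.}
Fix a hidden set of $h\approx n/\alpha$ \emph{hubs}. The stream has about
$\alpha h$ phases. Each phase involves about $N$ random hubs and two \emph{guests},
which are random vertices. If the guests are never adjacent, the hubs cover every
edge. If they are often adjacent, there is a matching of size $\Omega(n)$.

Suppose first that each phase is a matching. Then sampling and waiting solves the
problem: store an edge, discard it when an endpoint reappears, and try again. A
hub reappears after about $h/N$ phases, so one word of memory supports $\alpha N$
trials, and each trial finds a pair of guests with probability about $1/N$.

This calculation also suggests the remedy. If each phase is a \emph{dense} random
graph, a trial takes just as long but succeeds with probability only $1/N^2$. To
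do better, the algorithm must recognize a guest on arrival.

\paragraph{Recognizing guests.}
We regard a phase as a game between the past, the present and the future. The
past and the future both know the hubs. The present receives $s$ bits from the
past and sends $s$ bits to the future. Given the first message and the other
vertices of the phase, only about an $s/h$ fraction of all vertices can be noticeably less
likely to be hubs than they were a priori. We call these vertices \emph{exposed}.
We show that the guests that are not exposed are essentially uniformly hidden
among the vertices of the phase.

The present thus reveals $O(s^2/h^2)$ information about whether the guests are
adjacent. Summing over the phases gives Theorem~\ref{thm:large}.

\paragraph{Beyond $\sqrt n$ space.}
With $\sqrt n$ space, both guests of some phase will be exposed. So we use $c$
guests per phase, and join them by one of two graphs. One has a perfect matching,
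the other has a small vertex cover, and they cannot be told apart from the edges
touching any $4k$ vertices. The algorithm must now be lucky $k$ times in a single
phase, which has probability about $(c^{O(1)}s/n)^{k/2}$. This leaves room to take
$N\approx\sqrt n$, so that few pairs of vertices recur and the stream can be made
simple.

\subsection{Bounded-Arboricity Matching}

Consider running greedy on the \emph{reversed} stream. Whether an edge is matched
then depends only on later edges, so it can be found by sampling and waiting. But
the chain of dependencies may be very long.

We instead make $L$ numbered copies of each edge, and attach them to copies of the
vertices so that moving to a later neighbor always lowers the number. Greedy on
this graph has dependencies of depth at most $L$, all of which lead forward in the
stream. After reducing the maximum degree to $d$, each vertex needs fewer than
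$L+d$ copies. So for $L\gg d$ the fractional matching number is multiplied by
almost exactly $L$.

\section{Hidden Hubs: Instance and Basic Lemmas}\label{sec:hubs}

\subsection{Problem}

Both lower bounds use the distribution $\hubs$ of Figure~\ref{fig:hubs}. We encode
a graph $\Gamma$ on $[c]$ by signs $\Gamma_e$, one for each pair $e\subseteq[c]$,
with $+1$ denoting an edge. The pairs are listed in a fixed order.

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.95\textwidth}
$\hubs(\mathcal D)$

\medskip
\textbf{Parameters:} Positive integers $h,w,c,N,T$ with $c$ even, $cN\le h/2$ and
$hw\le n$, and a distribution $\mathcal D$ over graphs on $[c]$.

\medskip
\textbf{Vertices:} There are $h$ \emph{cells} of $w$ vertices each, and any other
vertices are isolated. Each cell independently has one uniformly random \emph{hub}.
The set of hubs is $H$.

\medskip
\textbf{Stream:} There are $T$ phases, each using fresh randomness as follows.
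\begin{enumerate}
\item Assign distinct, uniformly random cells to the positions $(i,j)\in[c]\times[N]$.
\item Choose $S\in[N]^c$ uniformly. If $j\ne S_i$, let $y_{i,j}$ be the hub of the
cell at position $(i,j)$. Let $y_{i,S_i}$, the $i$th \emph{guest}, be a uniformly
random vertex of the cell at position $(i,S_i)$.
\item Draw $\Gamma\sim\mathcal D$.
\item For each pair $e=\{i<i'\}$ in order, choose $X_e\in\{\pm1\}^{N\times N}$
uniformly subject to $X_e(S_i,S_{i'})=\Gamma_e$. Output \emph{block} $e$, which
consists of the edges $y_{i,j}y_{i',j'}$ with $X_e(j,j')=+1$.
\end{enumerate}

\textbf{Pruned version:} Omit an edge if some earlier phase used both of its cells.
\end{minipage}}
\caption{The hard distribution.}\label{fig:hubs}
\end{figure}

The pruned stream is simple. Note that pruning depends only on the choices of
cells, which are independent of $H$.

\subsection{Matching Size}

\begin{lemma}\label{lem:cover}
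If every graph in the support of $\mathcal D$ has a vertex cover of size at most
$\tau$, the stream has a vertex cover of size at most $h+T\tau$.
\end{lemma}
\begin{proof}
An edge with no hub endpoint joins two guests of one phase, and corresponds to an
edge of that phase's $\Gamma$.
\end{proof}

\begin{lemma}\label{lem:pairs}
Suppose $cT\le hw/50$ and, in the pruned version, $T(cN/h)^2\le1/100$. In each
phase, split the guests into $c/2$ pairs by a rule that depends only on $\Gamma$.
Call such a pair \emph{clean} if neither of its vertices was a guest in an earlier
phase and it is not subject to pruning. The clean pairs are disjoint, and with
probability at least $0.9$ there are at least $cT/4$ of them.
\end{lemma}
\begin{proof}
Disjointness follows from the definition. Each guest is uniform over $hw$ vertices
and independent of the earlier phases, so a pair contains an earlier guest with
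probability at most $2cT/(hw)\le1/25$. A phase uses two given cells with
probability at most $(cN/h)^2$, so a pair is subject to pruning with probability at
most $1/100$. The expected fraction of pairs that are not clean is thus at most
$1/20$. By Markov's inequality it exceeds $1/2$ with probability at most $0.1$.
\end{proof}

In both proofs we choose $\Dno$, $\Dyes$ and a number $\mu_0$ such that
$\hubs(\Dno)$ always has $\mu\le\mu_0$, while $\hubs(\Dyes)$ has $\mu>\alpha\mu_0$
with probability at least $0.89$. Testing whether an $\alpha$-approximation outputs
more than $\mu_0$ then has advantage at least $0.89\cdot\frac23-\frac13>\frac14$.

We give each potential update its own coins in advance, and fix all of the
algorithm's randomness so as to preserve this advantage. The final states under the
two distributions then have total variation distance at least $1/4$. From now on,
the state after a given block is a deterministic function of the state before it,
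the matrix $X_e$, the array $y$ and the cells used in earlier phases.

\subsection{Hiding the Guests}

Fix a phase, and condition on the cells used in all earlier phases. This leaves $H$
uniform. Let $A$ be the state at the start of the phase. The next lemma uses only
that $A$ takes at most $2^s$ values and that the fresh randomness of the phase is
independent of $(H,A)$. For $R\subseteq[c]$ we write $S_R=(S_i)_{i\in R}$.

\begin{lemma}\label{lem:hide}
Let $\Delta(a,y,S)\in[0,1]$. Suppose that for all $a$, $y$, $R\subseteq[c]$ and
$S_R$, the average of $\Delta(a,y,S)$ over the remaining coordinates of $S$ is at
most $\delta_{|R|}$. Then
\[
\E[\Delta(A,y,S)]\le n^{-2}+4\sum_{j=0}^{c}\left(\frac{12c^3s}{h}\right)^{j}\delta_j .
\]
\end{lemma}
\begin{proof}
For a set $W$ of vertices in distinct cells, let
$\ell_a(W)=\Pr[A=a\mid W\subseteq H]$, so that $\sum_a\ell_a(W)=1$. Say that
$(a,W)$ \emph{exposes} a vertex $v$, lying in a cell that $W$ does not meet, if
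\[
\ell_a(W\cup\{v\})<(1-1/c)\,\ell_a(W).
\]

We first claim that if $\ell_a(W)\ge e^{-3s}$, at most $6c^2sw$ vertices are exposed.
Let $\rho_v=\ell_a(W\cup\{v\})/\ell_a(W)$. Given $W\subseteq H$ and $A=a$, the vertex
$v$ is a hub with probability $\rho_v/w$. Apply Fact~\ref{fact:kl} to the cells
that $W$ does not meet. As the $\rho_v$ average to $1$ in each cell, we get
\[
\frac1w\sum_v(\rho_v\ln\rho_v-\rho_v+1)\le3s .
\]
Every term is nonnegative, and a term with $\rho_v\le1$ is at least
$(1-\rho_v)^2/2$. So each exposed vertex contributes at least $1/(2c^2)$ to the sum,
which proves the claim.

Let $y^{-R}$ be the set of entries of $y$ other than the guests indexed by $R$. It
depends on $S$ only through $S_R$. Let $\E_{\mathrm u}$ denote expectation when $S$
is uniform and, independently, $y$ is a uniform array of vertices in distinct cells.
In the actual phase the guests are uniform within their cells, and the other entries
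take given values exactly when these values are hubs. Therefore
\begin{equation}\label{eq:joint}
\E[\Delta(A,y,S)]=\E_{\mathrm u}\sum_a\ell_a(y^{-[c]})\,\Delta(a,y,S).
\end{equation}
The terms with $\ell_a(y^{-[c]})<2^{-s}n^{-2}$ contribute at most $n^{-2}$.

For any other term, start with $R=[c]$. While some guest indexed by $R$ is not
exposed by $(a,y^{-R})$, remove its index from $R$. Each removal multiplies
$\ell_a(y^{-R})$ by at least $1-1/c$, and $(1-1/c)^c\ge1/4$. So the final $R$ satisfies
\[
\ell_a(y^{-R})\ge\tfrac14\ell_a(y^{-[c]})\ge\tfrac14\,2^{-s}n^{-2}\ge e^{-3s},
\]
using $s\ge\log_2n\ge2$. Let $I_R(a,y,S_R)$ be the indicator that
$\ell_a(y^{-R})\ge e^{-3s}$ and that $(a,y^{-R})$ exposes all the guests indexed by $R$.
The remaining terms of~\eqref{eq:joint} then contribute at most
\[
4\sum_{R\subseteq[c]}\E_{\mathrm u}\sum_a\ell_a(y^{-R})\,I_R\,\Delta(a,y,S)
\le4\sum_{R\subseteq[c]}\delta_{|R|}\E_{\mathrm u}\sum_a\ell_a(y^{-R})\,I_R .
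\]
Here we averaged over the coordinates of $S$ outside $R$, which affect only $\Delta$.

Finally, fix $a$, $S_R$ and the entries of $y$ that make up $y^{-R}$. Under
$\E_{\mathrm u}$, the other $|R|$ entries can be drawn one at a time, each uniformly
from at least $hw/2$ vertices. By the claim, $I_R=1$ with probability at most
$(12c^2s/h)^{|R|}$. The lemma follows, as $\sum_a\ell_a(y^{-R})=1$ and at most $c^j$
sets $R$ have size $j$.
\end{proof}

\subsection{Transcripts of a Phase}\label{sec:transcripts}

Now also fix $A=a$ and $y$. The \emph{transcript} $\pi$ of the phase is the list of
states after each block. Let $P_0$ be its law when all the $X_e$ are uniform. Let
$P_{S,\Gamma}$ be its law given $S$ and $\Gamma$.

The event of seeing $\pi$ has the form $\bigwedge_e\{X_e\in\mathcal X_e\}$, where
$\mathcal X_e$ is determined by the states just before and after block $e$. Let
$b_e(j,j')$ be the mean of $X_e(j,j')$ over $\mathcal X_e$. For $e=\{i<i'\}$ we
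abbreviate $b_e=b_e(S_i,S_{i'})$.

\begin{lemma}\label{lem:bias}
For every $\pi$ with $P_0(\pi)>0$,
\[
\frac{P_{S,\Gamma}(\pi)}{P_0(\pi)}=\prod_e(1+\Gamma_eb_e).
\]
The same holds for a prefix of $\pi$, or when only some pairs $e$ have their entry
planted, with the product restricted to the corresponding pairs. Furthermore, under
$P_0$ and conditioned on the states before block $e$,
\[
\E\sum_{j,j'}b_e(j,j')^2\le2s .
\]
\end{lemma}
\begin{proof}
By Bayes' rule, fixing $X_e(S_i,S_{i'})=\Gamma_e$ multiplies the probability of
$\mathcal X_e$ by $1+\Gamma_eb_e$. The matrices are independent, which gives the
first part.

A sign with mean $b$ has relative entropy at least $b^2/2$ with respect to a uniform
sign. So by Fact~\ref{fact:kl}, $\sum_{j,j'}b_e(j,j')^2\le2\ln(1/\Pr[\mathcal X_e])$.
The expectation of the right side is twice the entropy of the next state, which is
at most $2s$.
\end{proof}

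\section{Lower Bound for Large Approximation Factors}

\thmlarge*
\begin{proof}
We may assume that $n$ is large and that $\alpha\le\sqrt n$ is an integer. Use the
unpruned stream with
\[
c=2,\qquad w=1000\alpha,\qquad h=4\lfloor n/(4w)\rfloor,\qquad N=h/4,\qquad T=10\alpha h .
\]
Let $\Dno$ be the empty graph, and let $\Dyes$ contain its single edge with
probability $1/2$. In the first case $\mu\le h$ by Lemma~\ref{lem:cover}. In the
second, each clean pair is an edge independently with probability $1/2$. So by
Lemma~\ref{lem:pairs} and a Chernoff bound, $\mu\ge T/8>\alpha h$ with probability at
least $0.89$.

Let $A_t$ be the state after phase $t$. Given $H$, these states form a Markov chain.
By the chain rule, the relative entropy between the two laws of $(H,A_0,\dots,A_T)$ is
\begin{equation}\label{eq:chain}
\sum_{t=1}^T\E_{\mathrm{no}}\KL\bigl(\Pr\nolimits_{\mathrm{no}}[A_t=\cdot\mid H,A_{t-1}]
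\,\big\|\,\Pr\nolimits_{\mathrm{yes}}[A_t=\cdot\mid H,A_{t-1}]\bigr).
\end{equation}
Given $(H,A_{t-1})$, the pair $(y,S)$ of phase $t$ has the same law in both cases.
Given $(y,S)$ as well, $A_t$ has law $P_0$ in the yes case, and density $1-b_e$ with
respect to $P_0$ in the no case, where $e=\{1,2\}$. By convexity and the inequality
$\KL\le\chi^2$, term $t$ is at most $\E_{\mathrm{no}}\Delta(A_{t-1},y,S)$, where
\[
\Delta(a,y,S)=\E_{\pi\sim P_0}b_e(S_1,S_2)^2 .
\]
By Lemma~\ref{lem:bias}, we may apply Lemma~\ref{lem:hide} with $\delta_0=2s/N^2$,
$\delta_1=2s/N$ and $\delta_2=1$. Each term of~\eqref{eq:chain} is therefore
$O(s^2/h^2)$, and their sum is $O(\alpha^2s^2/n)$. Since the final states have total
variation distance at least $1/4$, Pinsker's inequality gives $s=\Omega(\sqrt n/\alpha)$.

For simple streams we may assume $\alpha\le n^{1/4}/2$. Take the construction above
with $\lfloor\sqrt n\rfloor$ in place of $n$, so that $T\le\sqrt n$. Replace each
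vertex $v$ by the vertices $(v,x)$ for $x\in\Z_T$. Replace each edge $uv$ of phase
$t$, where $u<v$, by the edges $(u,x)(v,x+t)$ for $x\in\Z_T$. Different phases use
different shifts, so this is a simple stream on at most $n$ vertices. Every vertex
cover and every matching of the old graph gives one of $T$ times the size in the new
graph. An $\alpha$-approximation for the new stream therefore distinguishes the two
old distributions, and the same argument gives $s=\Omega(n^{1/4}/\alpha)$.
\end{proof}

\section{Lower Bound for Small Approximation Factors}

\subsection{The Guest Graphs}

\begin{definition}
Two distributions over graphs on $[c]$ are \emph{$K$-alike} if, for every
$Q\subseteq[c]$ with $|Q|\le K$, they give the same law to
$(\Gamma_e)_{e\cap Q\ne\emptyset}$.
\end{definition}

\begin{lemma}\label{lem:gadget}
For all integers $K,\alpha\ge2$ there are an even $c\le\alpha^{O(K^2\log K)}$ and
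$K$-alike distributions $\Dno,\Dyes$ over graphs on $[c]$ with the following
properties. Every graph from $\Dno$ has a vertex cover of size at most
$c/(10\alpha)$. Every graph from $\Dyes$ has a perfect matching.
\end{lemma}
\begin{proof}
Let $m=2K+1$. Let $G_0$ consist of two disjoint paths on $m$ vertices, and let $G_1$
consist of disjoint paths on $m-1$ and $m+1$ vertices. Let
$r=\lceil2m^2\ln(10\alpha)\rceil$ and $c=(2m)^r$. The tensor power $G^r$ has the
$r$-tuples of vertices of $G$ as its vertices, with two tuples adjacent when they are
adjacent in every coordinate. Let $\Dno$ and $\Dyes$ be $G_0^r$ and $G_1^r$ under a
uniformly random labeling by $[c]$.

The graph $G_1$ has a perfect matching. Applying it in every coordinate gives a
perfect matching of $G_1^r$.

Number the vertices of each path of $G_0$ from $1$ to $m$. An edge of $G_0^r$ changes
the parity of every coordinate, so the tuples with at most $r/2$ odd coordinates form a
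vertex cover. A random vertex of $G_0$ is odd with probability $\frac12+\frac1{2m}$.
By Hoeffding's inequality, the cover has size at most
$e^{-r/(2m^2)}c\le c/(10\alpha)$.

It remains to show that the distributions are $K$-alike. Write $\hom(F,G)$ for the
number of homomorphisms from $F$ to $G$, and $\inj(F,G)$ for the number of injective
ones. Call $F$ \emph{narrow} if it has a vertex cover of size at most $K$.

A connected narrow $F$ has diameter at most $2K=m-1$. Consider its homomorphisms to the
two-way infinite path, up to translation. Each has as its image a path with
$d\le m-1$ edges, and so has exactly $m'-d$ translates inside a path on $m'\ge m-1$
vertices. As $2(m-d)=(m-1-d)+(m+1-d)$, we get $\hom(F,G_0)=\hom(F,G_1)$. Homomorphism
counts multiply over the components of $F$ and over tensor factors. Hence
$\hom(F,G_0^r)=\hom(F,G_1^r)$ for every narrow $F$.

Now $\hom(F,G)$ is the sum of $\inj(F/\mathcal P,G)$ over the partitions $\mathcal P$
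of the vertices of $F$ into independent sets, and every quotient $F/\mathcal P$ of a
narrow graph is narrow. By induction on the number of vertices,
$\inj(F,G_0^r)=\inj(F,G_1^r)$ for every narrow $F$.

If $|Q|\le K$, any set $F$ of pairs meeting $Q$ is a narrow graph on $[c]$. A randomly
labeled $G$ contains it with probability $\inj(F,G)/c!$. By inclusion--exclusion, these
probabilities determine the law of $(\Gamma_e)_{e\cap Q\ne\emptyset}$.
\end{proof}

\subsection{Indistinguishability of a Phase}

We return to the setting of Section~\ref{sec:transcripts}, with $a$ and $y$ fixed.
Let $k\ge1$ be an integer, let $0<\beta\le1/c^2$, and suppose that $N\ge8^kc$. Fix
$R\subseteq[c]$ with $|R|<k$, and fix $S_R$. In this subsection, the other coordinates
of $S$ are uniform and independent.

\begin{definition}
Given $(\pi,S)$, a pair $e$ is \emph{heavy} if it is disjoint from $R$ and
$|b_e|>\beta$. Scan the pairs in order, and \emph{select} each heavy pair that is
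disjoint from those already selected. We say $(\pi,S)$ is \emph{lucky} if at least $k$
pairs are selected.
\end{definition}

There are at most $c^2/2$ pairs. So for any set $F$ of pairs with $|b_e|\le\beta$,
\begin{equation}\label{eq:light}
\frac12\le\prod_{e\in F}(1+\Gamma_eb_e)\le2 .
\end{equation}

\begin{lemma}\label{lem:lucky}
For every $\Gamma$, if $\pi\sim P_{S,\Gamma}$, then $(\pi,S)$ is lucky with probability
at most
\[
2^{O(k^2)}\left(\frac{c^4s}{\beta^2N^2}\right)^{k/2}.
\]
\end{lemma}
\begin{proof}
Fix pairs $e_1,\dots,e_k$, in increasing order, that are disjoint from each other and
from $R$. Let $Q=R\cup e_1\cup\dots\cup e_k$, so that $|Q|<3k$. Let $\mathcal B$ be the
event that these are the first $k$ pairs selected, and let
$\mathcal B'\supseteq\mathcal B$ be the event that they are all heavy. Write $\Pr_Q$ for
the experiment in which only the pairs meeting $Q$ are planted, and $\Pr_0$ for the one
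in which none are.

The event $\mathcal B$ is determined by $S$ and the transcript up to block $e_k$. When
it holds, no earlier pair disjoint from $Q$ is heavy. So by Lemma~\ref{lem:bias}
and~\eqref{eq:light}, planting those pairs at most doubles the probability of this
prefix. Thus
\[
\Pr[\mathcal B]\le2\Pr\nolimits_Q[\mathcal B]\le2\Pr\nolimits_Q[\mathcal B'].
\]

The event $\mathcal B'$ depends only on $S_Q$ and the matrices $X=(X_e)_e$. Averaging
over $S_i$ for $i\notin Q$, the density of $(X,S_Q)$ under $\Pr_Q$ with respect to
$\Pr_0$ is at most
\[
2^{\binom{|Q|}2}\prod_{i\notin Q}Z_i .
\]
Here $Z_i$ is $2^{|Q|}$ times the fraction of $j\in[N]$ such that, for every $q\in Q$,
the entry joining positions $(i,j)$ and $(q,S_q)$ equals $\Gamma_{\{i,q\}}$. Under
$\Pr_0$ and given $S_Q$, the $Z_i$ are independent, as they involve different matrices.
Each is an average of $N$ independent variables with mean $1$ and variance at most
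$2^{|Q|}$, so $\E Z_i^2\le1+8^k/N\le1+1/c$. The density therefore has second moment
$2^{O(k^2)}$, and by Cauchy--Schwarz,
\[
\Pr\nolimits_Q[\mathcal B']\le2^{O(k^2)}\Pr\nolimits_0[\mathcal B']^{1/2}.
\]

Let $f_l$ be the fraction of entries $(j,j')$ with $|b_{e_l}(j,j')|>\beta$. Under $\Pr_0$
the transcript is independent of $S$, and the pairs $e_l$ use disjoint, uniform
coordinates of $S$. So $\Pr_0[\mathcal B']=\E_{P_0}[f_1\cdots f_k]$. Each $f_l$ is
determined by the transcript up to block $e_l$. By Lemma~\ref{lem:bias}, its expectation
given the earlier states is at most $2s/(\beta^2N^2)$. Hence
$\Pr_0[\mathcal B']\le(2s/(\beta^2N^2))^k$.

A union bound over the at most $c^{2k}$ choices of $e_1,\dots,e_k$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:phase}
Let $\Dno$ and $\Dyes$ be $4k$-alike, and let $P_{S,\mathrm{no}}$ and
$P_{S,\mathrm{yes}}$ be the corresponding averages of $P_{S,\Gamma}$. Then
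\[
\E_S\TV(P_{S,\mathrm{no}},P_{S,\mathrm{yes}})
\le2(c^2\beta)^k+2^{O(k^2)}\left(\frac{c^4s}{\beta^2N^2}\right)^{k/2}.
\]
\end{lemma}
\begin{proof}
Let $\Lambda=\prod_e(1+\Gamma_eb_e)$, and let $\E_{\mathrm{no}}$ and $\E_{\mathrm{yes}}$
denote expectations over $\Gamma$. By Lemma~\ref{lem:bias}, the left side is
\[
\tfrac12\E_S\E_{\pi\sim P_0}\bigl|\E_{\mathrm{no}}\Lambda-\E_{\mathrm{yes}}\Lambda\bigr|.
\]
For lucky $(\pi,S)$, we bound the absolute value by
$\E_{\mathrm{no}}\Lambda+\E_{\mathrm{yes}}\Lambda$. By Lemma~\ref{lem:lucky}, these
contribute at most the second term of the claimed bound.

Now fix $(\pi,S)$ that is not lucky. Let $Q$ be the union of $R$ and the selected pairs.
Then $|Q|<3k$, and every pair disjoint from $Q$ has $|b_e|\le\beta$. Write
\[
\Lambda=\Lambda_Q\sum_F\prod_{e\in F}\Gamma_eb_e,\qquad
\Lambda_Q=\prod_{e\cap Q\ne\emptyset}(1+\Gamma_eb_e),
\]
where $F$ ranges over the sets of pairs disjoint from $Q$. If $|F|<k$, the term for $F$
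depends only on pairs meeting a set of fewer than $4k$ vertices, namely $Q$ together with
one endpoint of each pair in $F$. So it has the same expectation in both cases.

By~\eqref{eq:light} we have $0\le\Lambda_Q\le2\Lambda$, so the other terms have total
absolute value at most
\[
\Lambda_Q\sum_{j\ge k}(c^2\beta/2)^j\le2(c^2\beta)^k\Lambda .
\]
Thus $|\E_{\mathrm{no}}\Lambda-\E_{\mathrm{yes}}\Lambda|\le
2(c^2\beta)^k(\E_{\mathrm{no}}\Lambda+\E_{\mathrm{yes}}\Lambda)$. Since
$\E_{\pi\sim P_0}\Lambda=1$, these $(\pi,S)$ contribute at most $2(c^2\beta)^k$.
\end{proof}

\subsection{Streaming Lower Bound}

\thmmain*
\begin{proof}
As $\lceil\alpha\rceil\le\alpha^2$, we may assume that $\alpha$ is an integer. Let
$k=\lceil8/\delta\rceil$, and take $c,\Dno,\Dyes$ from Lemma~\ref{lem:gadget} with
$K=4k$. Since $c\le\alpha^{O(k^2\log k)}$, it suffices to prove that
\begin{equation}\label{eq:goal}
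s\ge\frac{n^{1-8/k}}{8\cdot10^6\,\alpha^2c^9}
\end{equation}
when $n$ is large in terms of $k$. This is trivial unless $n\ge8\cdot10^6\alpha^2c$, which
we now assume. Use the pruned stream with
\[
w=1000\alpha,\qquad h=c\left\lfloor\frac n{cw}\right\rfloor,\qquad
N=\left\lfloor\sqrt{\frac h{1000\alpha c}}\right\rfloor,\qquad T=\frac{10\alpha h}c .
\]
Then $cN\le h/2$, the conditions of Lemma~\ref{lem:pairs} hold, and
$N^2\ge n/(8\cdot10^6\alpha^2c)$.

In the no case, Lemma~\ref{lem:cover} gives $\mu\le2h$. In the yes case, pair the guests
by a perfect matching of $\Gamma$. Lemma~\ref{lem:pairs} then gives
$\mu\ge cT/4>2\alpha h$ with probability at least $0.9$. So the final states in the two
cases have total variation distance at least $1/4$.

Let $\xi=n^{-2/k}$, and suppose that~\eqref{eq:goal} fails. Then $s\le\xi^4N^2/c^8$. For
$t=0,\dots,T$, let hybrid $t$ use $\Dyes$ in the first $t$ phases and $\Dno$ in the rest.
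To compare hybrids $t-1$ and $t$, condition on $H$, on the cells used before phase $t$,
and on $(A,y,S)$ for phase $t$. These have the same joint law in both hybrids. Given them,
the final state is obtained from the state after phase $t$ by the same random map in both.
The distance between the final states is therefore at most $\E\Delta(A,y,S)$, where
\[
\Delta(a,y,S)=\TV(P_{S,\mathrm{no}},P_{S,\mathrm{yes}}).
\]

We bound this for each choice of the earlier cells. As $s\ge1$, we have
$N\ge c^4/\xi^2\ge8^kc$ for large $n$. Take $\beta=\xi/c^2$, so that
$c^4s/(\beta^2N^2)\le\xi^2$. By Lemma~\ref{lem:phase}, we may apply Lemma~\ref{lem:hide}
with $\delta_j=2^{O(k^2)}\xi^k$ for $j<k$ and $\delta_j=1$ for $j\ge k$. Also
$12c^3s/h\le\xi\le1/2$, since $N^2\le h/1000$ and $n$ is large. So
\[
\E\Delta(A,y,S)\le n^{-2}+2^{O(k^2)}\xi^k+4\sum_{j\ge k}\xi^j=2^{O(k^2)}n^{-2}.
\]
Summing over the $T\le n$ phases, hybrids $0$ and $T$ have final states at distance at most
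$2^{O(k^2)}/n$. For large $n$ this is less than $1/4$, a contradiction.
\end{proof}

\section{Bounded-Arboricity Matching}

\subsection{Problem}

The input is a simple stream whose graph $G$ has arboricity at most $\kappa$. In
particular, any $m$ vertices span at most $\kappa m$ edges. Let
\[
d=\lceil2\kappa+4\kappa/\eps\rceil,\qquad L=\lceil d/\eps\rceil,\qquad
\lambda=C_0\,\eps^{-2}\log n,
\]
where $C_0$ is a large absolute constant.

\begin{definition}
For an edge $e$ with endpoint $v$, let $r_v(e)$ be the number of edges at $v$ that arrive
after $e$, and let $e_v^j$ be the $j$th of them. The edge $e=uv$ is \emph{recent} if
$r_u(e)<d$ and $r_v(e)<d$. We write $G_d$ for the graph of recent edges.
\end{definition}

\begin{definition}
For $t\in[L]$, let $g(e,t)=1$ if $e$ is recent and $g(e_v^j,t-j)=0$ for both endpoints $v$
and all $1\le j\le\min\{t-1,r_v(e)\}$. Otherwise, let $g(e,t)=0$. Then
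\[
Z_e=\frac1{L+d}\sum_{t=1}^Lg(e,t),\qquad Z=\sum_eZ_e .
\]
\end{definition}

\subsection{Algorithm}

A \emph{watcher} for $e$ with budget $t$ is started when $e$ arrives. It stores $e$ and counts
the later edges at each endpoint. When $e_v^j$ arrives with $j<t$, it starts its own watcher for
$e_v^j$ with budget $t-j$. By induction on $t$, at the end of the stream it can compute
$g(e,t')$ for every $t'\le t$.

\begin{enumerate}
\item Start with $i=0$ and an empty sample.
\item When an edge $e$ arrives:
\begin{enumerate}
\item Pass it to all existing watchers.
\item Give it an independent random level, which is at least $l$ with probability $2^{-l}$.
If the level is at least $i$, add $e$ to the sample with a watcher of budget $L$.
\item Discard the sampled edges that are no longer recent, along with their watchers.
\item While the sample has more than $4d\lambda$ edges, increase $i$ and discard in the same
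way the sampled edges of level below $i$.
\end{enumerate}
\item Return $\widetilde Z=2^i\sum_eZ_e$, where the sum is over the sample.
\end{enumerate}

\subsection{Space Complexity}

\begin{lemma}\label{lem:space}
The algorithm can be run in $2^{O(\kappa/\eps^2)}\log^2n$ bits.
\end{lemma}
\begin{proof}
Let $W(t)$ count a watcher of budget $t$ together with its descendants. Then
$W(t)\le1+2\sum_{t'<t}W(t')$, so $W(t)\le3^{t-1}$. Each watcher takes $O(\log n+\log L)$ bits,
and the sample has $O(d\lambda)$ edges. We abort if $i$ exceeds $\log_2n$, so larger levels
need not be distinguished. The abort does not occur on the good event of
Lemma~\ref{lem:sample}.
\end{proof}

\subsection{Correctness}

The first lemma is a fractional form of the sparsifier of~\cite{Sol18}.

\begin{lemma}\label{lem:sparse}
$\mu^*(G)\le(1+\eps)\mu^*(G_d)$.
\end{lemma}
\begin{proof}
By duality and half-integrality, $G_d$ has a fractional vertex cover $z$ of weight
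$\mu^*(G_d)$ with values in $\{0,\frac12,1\}$. Its support $U$ has size at most $2\mu^*(G_d)$.
Let $B$ be the set of vertices $v$ that have degree more than $d$ in $G$ and $z_v<1$. Every edge
that is not recent has an endpoint of degree more than $d$. So raising $z$ to $1$ on $B$ covers
$G$, and it suffices to show that $|B|\le\eps\mu^*(G_d)$.

Let $uv$ be one of the last $d$ edges at some $v\in B$. If $u$ has degree more than $d$, then
$u\in B\cup U$. Otherwise $uv$ is recent, so $z_u\ge1-z_v>0$ and $u\in U$. Hence $B\cup U$ spans
at least $d|B|/2$ edges, and
\[
d|B|/2\le\kappa\bigl(|B|+2\mu^*(G_d)\bigr).
\]
This gives $|B|\le4\kappa\mu^*(G_d)/(d-2\kappa)\le\eps\mu^*(G_d)$.
\end{proof}

\begin{lemma}\label{lem:lift}
$\mu^*(G)/(2(1+\eps)^2)\le Z\le\mu^*(G)$.
\end{lemma}
\begin{proof}
Define a graph $G'$ as follows. For each recent edge $e=uv$ and each $t\in[L]$, it has an edge
$(e,t)$ joining the vertices $(u,t-r_u(e))$ and $(v,t-r_v(e))$. Each vertex of $G$ has fewer than
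$L+d$ copies in $G'$.

Two edges $(e,t)$ and $(e',t')$, with $v\in e\cap e'$, share a copy of $v$ exactly when
$t-t'=r_v(e)-r_v(e')$. So distinct edges with the same $t$ are disjoint, and the neighbors of
$(e,t)$ with a smaller second coordinate are the edges of $G'$ of the form $(e_v^j,t-j)$. It
follows that $M=\{(e,t):g(e,t)=1\}$ is the greedy matching of $G'$ in order of increasing $t$.

As $M$ uses each copy of a vertex at most once, $(Z_e)_e$ is a fractional matching of $G$. This
gives $Z\le\mu^*(G)$.

Conversely, take a maximum fractional matching of $G_d$ and give each $(e,t)$ the weight of $e$.
A vertex of $G'$ meets at most one copy of each edge, so this is a fractional matching of $G'$, of
weight $L\mu^*(G_d)$. The endpoints of $M$ cover $G'$, so $2|M|\ge L\mu^*(G_d)$. Therefore
\[
Z=\frac{|M|}{L+d}\ge\frac{\mu^*(G_d)}{2(1+\eps)},
\]
and the result follows from Lemma~\ref{lem:sparse}.
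\end{proof}

\begin{lemma}\label{lem:sample}
With probability at least $2/3$, $|\widetilde Z-Z|\le\eps Z$.
\end{lemma}
\begin{proof}
An edge that stops being recent never becomes recent again. So the sample always consists of the
currently recent edges of level at least $i$. At any time the recent edges form a subgraph of $G$
of maximum degree at most $d$. Giving each of them weight $1/d$ shows that there are at most
$d\mu^*(G)$.

Let $i_0\ge0$ be the least integer with $2^{-i_0}\mu^*(G)\le2\lambda$, so that $i_0\le\log_2n$. At
any time, the expected number of recent edges of level at least $i_0$ is at most $2d\lambda$. By a
Chernoff bound and a union bound over the at most $n^2$ updates, with probability $0.9$ this number
never exceeds $4d\lambda$. In that case $i\le i_0$ throughout.

At level $0$ the estimate is exact. For $1\le l\le i_0$, Lemma~\ref{lem:lift} gives
$2^{-l}Z\ge2^{-l}\mu^*(G)/8>\lambda/8$. Each $Z_e$ lies in $[0,1]$. So by another Chernoff bound and
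union bound, with probability $0.9$ the estimates at all of these levels are within $\eps Z$ of $Z$.
\end{proof}

\thmalg*
\begin{proof}
By Lemmas~\ref{lem:lift} and~\ref{lem:sample}, with probability at least $2/3$ the number
$\widetilde Z/(1+\eps)$ lies between $\frac{1-\eps}{2(1+\eps)^3}\mu^*(G)$ and $\mu^*(G)$. Scaling
$\eps$ down by a constant gives the factor $2+\eps$, and Lemma~\ref{lem:space} gives the space bound.
The claims for $\mu$ follow because $\frac23\mu^*\le\mu\le\mu^*$, with $\mu=\mu^*$ in bipartite graphs.
\end{proof}

\end{document}
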